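# Lévy's criterion for embedding in $L_p$ fails for invariant metrics on the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<p\le2$, a normed space embeds isometrically in $L_p$ exactly when $\exp(-\|x\|^p)$ is positive definite. We prove that, for $1\le p<2$, this criterion fails for translation invariant metrics, even up to constant factors. For every $p<2$ there is an invariant metric $d$ on $\mathbb Z$ such that all the functions $\exp(-td^p)$ are positive definite, but $(\mathbb Z,d)$ has no bi-Lipschitz embedding in $L_1$. Thus the Goemans–Linial conjecture is false for abelian groups, which answers a question of Austin, Naor and Valette. The proof rests on a second derivative test for invariant metrics that embed in $L_1$.

## 1. Introduction

A normed space $(\mathbb R^n,\|\cdot\|)$ is isometric to a subspace of $L_p$ if and only if
$$\|x\|^p=\int_{S^{n-1}}|(x,u)|^p\,d\mu(u)\tag{1}$$
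for some positive measure $\mu$. By the work of Lévy [16] and of Bretagnolle, Dacunha-Castelle and Krivine [5], for $0<p\le 2$ this happens precisely when $\exp(-\|x\|^p)$ is positive definite. This criterion turns Schoenberg's problem on positive definite functions [19] into an embedding problem, and it underlies Koldobsky's solution [11] and his second derivative test [12].

Positive definiteness makes sense on every abelian group $\Gamma$, so one may ask whether the criterion needs scalar multiplication. An *invariant metric* on $\Gamma$ is an even subadditive function $d\ge0$ vanishing only at $0$; the distance between $x$ and $y$ is $d(x-y)$. An even real function $\psi$ with $\psi(0)=0$ is *negative definite* if $e^{-t\psi}$ is positive definite for all $t>0$. A metric $d$ has *negative type* if $d$ is negative definite. We write $c_1(\Gamma,d)$ for the infimum of those $D$ for which some $f:\Gamma\to L_1$ satisfies
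$$d(x-y)\le\|f(x)-f(y)\|\le D\,d(x-y).$$
Austin, Naor and Valette [2] asked whether $c_1(\Gamma,d)$ is bounded by an absolute constant for all invariant metrics of negative type on finite abelian groups.

Here is a tempting but incorrect argument for a positive answer. Suppose that a metric of negative type on $\mathbb R^n$ resembles a norm $\|\cdot\|_t$ at distances of order $t$, and that this norm varies slowly with $t$. Each $\|\cdot\|_t$ has a representation (1) with $p=1$ and a measure $\mu_t$. The triangle inequality makes the norms decrease in $t$. So one tries to recover $d$ by integrating the $L_1$-embeddable distances $\min(|(x,u)|,t)$ against $-\partial_t\mu_t\,dt$.

The flaw is that $-\partial_t\mu_t$ need not be positive. The triangle inequality says only that $\int\Phi\,d\mu_t$ decreases when $\Phi$ is a positive combination of the functions $|(x,\cdot)|$. An embedding in $L_1$, as we shall see, forces the same monotonicity for *every* norm $\Phi$. The two requirements agree in the plane. In higher dimensions they differ, because not every norm has the form (1). We show that the difference can accumulate over many scales.

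**Theorem 1.** *Let $0<p<2$.*

(i) *There is an invariant metric $d$ on $\mathbb Z$ such that $d^p$ is negative definite and $c_1(\mathbb Z,d)=\infty$.*

(ii) *For every sufficiently large $N$, the cyclic group $\mathbb Z_N$ has an invariant metric $d$ such that $d^p$ is negative definite and*
$$c_1(\mathbb Z_N,d)\ge c(p)\sqrt{\frac{\log\log N}{\log\log\log N}}.$$

(iii) *For every sufficiently large $m$, there are $n\le m$ and an invariant metric $d$ on $\mathbb Z_m^n$ such that $d^p$ is negative definite and*
$$c_1(\mathbb Z_m^n,d)\ge c(p)\sqrt{\frac{\log m}{\log\log m}}.$$

*Here $c(p)>0$ depends only on $p$.*

The case $p=1$ answers the question of [2]. Since $L_q$ embeds in $L_1$ for $1\le q\le2$, the metric in (i) embeds in none of these spaces. The restriction $p<2$ is necessary: if $d^2$ is negative definite, then $d$ is a Hilbert space metric [19].

Section 2 contains the test. In Section 3 we apply it to an explicit metric built from Orlicz functions, and in Section 4 we deduce Theorem 1. Section 5 gives a positive counterpart: on an abelian group of order $N$, any one scale of an invariant metric of negative type embeds in $L_1$ with loss $O(\log\log N)$.

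We close the introduction with some history. Goemans [9] and Linial [17] asked whether all finite metrics of negative type embed in $L_1$ with bounded distortion. Equivalently, they asked whether the semidefinite relaxation of the sparsest cut problem has bounded integrality gap. Khot and Vishnoi [10] gave the first counterexample. A second comes from the Heisenberg group, through the work of Lee and Naor [14] and Cheeger and Kleiner [7]. It was made quantitative in [8], and Naor and Young [18] obtained the lower bound $c\sqrt{\log N}$ for $N$ points, which is sharp by [6].

Neither example is an invariant metric on an abelian group, and the known results for such metrics pointed the other way. Besides the theorem on norms, there is the bound $c_1(\Gamma,d)\le C\log m$ of [2] for groups of exponent $m$. Theorem 1(iii) shows that a power of $\log m$ is unavoidable there. To our knowledge, no unbounded lower bound was known for abelian groups.

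Several ideas below have earlier sources. Smoothing an embedding and selecting a good scale is Bourgain's method [4]. Telescoping a monotone quantity over scales is central to [8, 15]. The distinction between inclusion of zonoids and convex order is known in statistics; see [13]. From [12] we take the idea of differentiating the integral in (1) twice, although we apply it in the dual variable.

## 2. A second derivative test for invariant metrics

We write $|x|$ for the Euclidean norm and $\|\cdot\|$ for the norm of $L_1$. A continuous function $\rho$ on $\mathbb R^k$ is an *$L_1$-distance* if $\rho(x-y)=\|f(x)-f(y)\|$ for some map $f:\mathbb R^k\to L_1(\mu)$. It may vanish outside the origin. For a random vector $\zeta$ and $t>0$, put
$$\rho_\zeta(t)=\frac{\mathbb E\rho(t\zeta)}{t}.$$

**Theorem 2.** *Let $\xi,\eta$ be random vectors in $\mathbb R^k$ with $\mathbb E|\xi|^2\le 2$ and $\mathbb E|\eta|^2\le2$. Let $\Lambda\ge0$ be such that*
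$$\Phi(u)=\Lambda\,\mathbb E|(u,\xi)|-\mathbb E|(u,\eta)|$$
*is convex. If $\rho$ is an $L_1$-distance with $\rho(x)\le A(1+|x|)$, then for $1\le K\le s\le t$,*
$$\rho_\eta(s)-\rho_\eta(t)\le\Lambda\big(\rho_\xi(s/K^2)-\rho_\xi(K^2t)\big)+\frac{7(\Lambda+1)Ak}{K}.$$

Fix $\rho$ and a corresponding map $f$. Let $g$ be a centered Gaussian vector with covariance $I/k$, so that $\mathbb E|g|^2=1$. Put $f_r(x)=\mathbb Ef(x+rg)$.

**Remarks.** (i) The map $f$ is continuous and grows at most linearly, so $f_r$ is smooth. For $r\ge1$,
$$\|f_r(x)-f(x)\|\le(\mathbb E\rho(rg)^2)^{1/2}\le2Ar.$$
Differentiation of the Gaussian density gives
$$\partial_vf_r(x)=\frac kr\,\mathbb E\big[(g,v)\,(f(x+rg)-f(x))\big],$$
$$\partial_v^2f_r(x)=\frac k{r^2}\,\mathbb E\big[(k(g,v)^2-|v|^2)\,(f(x+rg)-f(x))\big].$$
By the Cauchy–Schwarz inequality, for $r\geq 1$,
$$\|\partial_vf_r(x)\|\le2A\sqrt k\,|v|,\qquad\|\partial_v^2f_r(x)\|\le2\sqrt2\,Ak|v|^2/r.$$

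(ii) For a bounded measurable function $h$ on $\mathbb R^k$, let $\mathcal Mh$ be the limit, along a fixed free ultrafilter, of its averages over the balls $B_R$, $R\in\mathbb N$. This is a positive linear functional with $\mathcal M1=1$. Suppose that $|h(x,v)|\le C(1+|v|)$, and that $Z,\zeta$ are random vectors, possibly dependent, with $\mathbb E|\zeta|<\infty$. Then
$$\mathcal M\,\mathbb Eh(\cdot+Z,\zeta)=\mathcal M\,\mathbb Eh(\cdot,\zeta).$$
This follows by dominated convergence, since $\operatorname{vol}(B_R\triangle(B_R+Z))/\operatorname{vol}B_R\to0$.

We use the notation
$$a_\zeta(r)=\mathcal M\,\mathbb E\|\partial_\zeta f_r(\cdot)\|.$$

*Proof of Theorem 2.* Regard $\nabla f_r(x)$ as an element of $L_1(\mu;\mathbb R^k)$. By Fubini's theorem,
$$h_r(x):=\int\Phi(\nabla f_r(x))\,d\mu=\Lambda\,\mathbb E\|\partial_\xi f_r(x)\|-\mathbb E\|\partial_\eta f_r(x)\|.$$
Take $r=s/K\ge1$ and $r'=Kt$, and let $Z=\sqrt{r'^2-r^2}\,g$. Then $\nabla f_{r'}(x)=\mathbb E\nabla f_r(x+Z)$, so Jensen's inequality gives $h_{r'}(x)\le\mathbb Eh_r(x+Z)$. Applying $\mathcal M$ and Remark (ii), we get
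$$a_\eta(r)-a_\eta(r')\le\Lambda\big(a_\xi(r)-a_\xi(r')\big).$$
Lemma 1 below yields
$$\rho_\eta(s)-\rho_\eta(t)\le a_\eta(r)-a_\eta(r')+7Ak/K,$$
$$a_\xi(r)-a_\xi(r')\le\rho_\xi(s/K^2)-\rho_\xi(K^2t)+7Ak/K.$$
The three inequalities prove the theorem. ∎

**Lemma 1.** *If $r,K\ge1$ and $\mathbb E|\zeta|^2\le2$, then*
$$\rho_\zeta(Kr)-4A/K\le a_\zeta(r)\le\rho_\zeta(r/K)+3Ak/K.$$

*Proof.* By Remark (i), for all $x,v$ and $t>0$,
$$\rho(tv)\le4Ar+t\int_0^1\|\partial_vf_r(x+\tau tv)\|\,d\tau.$$
Put $t=Kr$ and $v=\zeta$, take expectations, and apply $\mathcal M$. Remark (ii), with $Z=\tau t\zeta$ and $\tau$ uniform on $[0,1]$, gives the first inequality.

Taylor's formula and the bound $\|f_r(x+tv)-f_r(x)\|\le\rho(tv)$ give
$$\|\partial_vf_r(x)\|\le\frac{\rho(tv)}t+\sqrt2\,Ak|v|^2\,\frac tr.$$
The second inequality follows on taking $t=r/K$ and $v=\zeta$. ∎

The convexity hypothesis of Theorem 2 is checked by comparing second derivatives.

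**Lemma 2.** *Let $k\ge2$ and $0<\delta\le1$, and let $P_1,\dots,P_b$ be orthogonal projections of $\mathbb R^k$ with sum $I$. Let $g'$ be an independent copy of $g$, and let $a$ be uniform on $\{1,\dots,b\}$ and independent of $g,g'$. Then the hypotheses of Theorem 2 hold for*
$$\xi=g,\qquad\eta=\sqrt b\,P_ag+\delta g',\qquad\Lambda=2/\delta.$$

*Proof.* We have $\mathbb E|\eta|^2=1+\delta^2\le2$. Put $Q_a(u)=b|P_au|^2+\delta^2|u|^2$. Up to a positive factor, $\Phi(u)$ equals
$$\frac2\delta|u|-\frac1b\sum_{a=1}^b\sqrt{Q_a(u)}.$$
Let $u\ne0$. By homogeneity, $u$ is in the kernel of the Hessian at $u$, so it suffices to differentiate in directions $w\perp u$. For such $w$ we have $\partial_w^2|u|=|w|^2/|u|$, whereas
$$\frac1b\sum_a\partial_w^2\sqrt{Q_a(u)}\le\frac1b\sum_a\frac{Q_a(w)}{\sqrt{Q_a(u)}}\le\frac{(1+\delta^2)|w|^2}{\delta|u|}.$$
Hence $\Phi$ is convex on each line missing the origin, and by continuity on every line. ∎

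## 3. Application to metrics of Orlicz type

Fix $1<p<2$ and an integer $L\ge2$. Put
$$\delta=L^{-1/2},\qquad b=\lceil L^{p/(2-p)}\rceil,\qquad k=bL,\qquad n=k^L.$$
Then $b^{1/2-1/p}\le\delta$. Split the coordinates of $\mathbb R^k$ into $b$ blocks of size $L$, and let $P_1,\dots,P_b$ be the corresponding projections. Identify $\mathbb R^n$ with the Euclidean tensor power $(\mathbb R^k)^{\otimes L}$.

Let $\omega$ be uniform on $\{1,\dots,b\}^L$. For $0\le j\le L$, define
$$S_j(x,\omega)=b^j\,\big|(P_{\omega_1}\otimes\dots\otimes P_{\omega_j}\otimes I\otimes\dots\otimes I)x\big|^2,$$
$$\|x\|_{(j)}=\big(\mathbb E_\omega S_j(x,\omega)^{p/2}\big)^{1/p},\qquad H_j(x)=\mathbb E_\omega\big(1-e^{-S_j(x,\omega)}\big).$$
For fixed $x$, the sequence $S_j$ is a martingale. Jensen's inequality therefore gives
$$H_0\ge H_1\ge\dots\ge H_L,\qquad |x|=\|x\|_{(0)}\ge\dots\ge\|x\|_{(L)}.\tag{2}$$
Since $p<2$, we also have $\|x\|_{(L)}\ge b^{L(1/2-1/p)}|x|\ge|x|/\sqrt n$.

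Our metric will pass through these norms as the scale increases. Let $K\ge2$, to be specified after Lemma 3, and put
$$R_j=K^{6j},\qquad\varepsilon=\tfrac12\min(p-1,2-p),\qquad\gamma=\varepsilon/p.$$
For $\tau>0$, set $W_0(\tau)=1$, $W_{L+1}(\tau)=0$, and
$$W_j(\tau)=\frac{\tau^\varepsilon}{\tau^\varepsilon+R_j^\varepsilon},\qquad1\le j\le L.$$
The functions $w_j=W_j-W_{j+1}$, $0\le j\le L$, are positive and have sum one. Choose $\kappa=\kappa(p)$ so that
$$\kappa\int_0^\infty(1-e^{-s^2/\tau^2})\tau^{p-1}\,d\tau=s^p,\qquad s\ge0.$$
Then $\kappa\int_0^\infty H_j(x/\tau)\tau^{p-1}d\tau=\|x\|_{(j)}^p$. Define
$$\psi(x)=\kappa\int_0^\infty\sum_{j=0}^Lw_j(\tau)H_j(x/\tau)\,\tau^{p-1}\,d\tau,\qquad d=\psi^{1/p}.\tag{3}$$

**Lemma 3.** *The function $d$ is an invariant metric on $\mathbb R^n$, the function $d^p$ is negative definite, and $|x|/\sqrt n\le d(x)\le|x|$. For $1\le j\le L$,*
$$\|x\|_{(j-1)}-C_p|x|^{1+\gamma}R_j^{-\gamma}\le d(x)\le\|x\|_{(j)}+C_p|x|^{1-\gamma}R_j^\gamma,\tag{4}$$
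*where $C_p$ depends only on $p$.*

*Proof.* Each $S_j(\cdot,\omega)$ is a nonnegative quadratic form, so $e^{-S_j(\cdot,\omega)}$ is positive definite. Hence $H_j$ and $\psi$ are negative definite; see [3] for the standard properties of this class. By (2), $\|x\|_{(L)}\le d(x)\le|x|$.

The triangle inequality will follow from two properties of $\psi$.

First, $\psi$ is convex. Put $\theta_j(\tau)=\tau^pw_j(\tau)$. The identity $\tau W_j'=\varepsilon W_j(1-W_j)$, valid for $0\le j\le L+1$, gives
$$q_j:=\frac{\tau\theta_j'}{\theta_j}=p+\varepsilon(1-W_j-W_{j+1})\ge1+\varepsilon,$$
$$\frac{\tau^2\theta_j''}{\theta_j}=q_j(q_j-1)+\tau q_j'\ge\varepsilon-\frac{\varepsilon^2}2>0.$$
Thus $\theta_j$ is increasing and convex, and so is the Orlicz function
$$M_j(s)=\kappa\int_0^\infty(1-e^{-1/\sigma^2})\,\theta_j(s\sigma)\,\frac{d\sigma}\sigma.$$
A change of variable in (3) shows that
$$\psi(x)=\sum_j\mathbb E_\omega M_j\Big(\sqrt{S_j(x,\omega)}\Big).$$
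Each $\sqrt{S_j(\cdot,\omega)}$ is a seminorm, so $\psi$ is convex.

Second, $\psi(\lambda x)\le\lambda^p\psi(x)$ for $\lambda\ge1$. Indeed, summation by parts gives
$$\frac{\psi(\lambda x)}{\lambda^p}=|x|^p-\kappa\sum_{j=1}^L\int_0^\infty W_j(\lambda\tau)\,(H_{j-1}-H_j)(x/\tau)\,\tau^{p-1}\,d\tau.$$
The right side is nonincreasing in $\lambda$, by (2) and the monotonicity of $W_j$.

Now let $x,y\ne0$, and put $\alpha=d(x)$ and $\beta=d(y)$. The two properties give
$$\psi(x+y)\le\frac\alpha{\alpha+\beta}\,\psi\Big(\frac{\alpha+\beta}\alpha x\Big)+\frac\beta{\alpha+\beta}\,\psi\Big(\frac{\alpha+\beta}\beta y\Big)\le(\alpha+\beta)^p.$$
So $d$ is a metric.

Finally, (2) implies
$$H_{j-1}-W_jH_0\le\sum_iw_iH_i\le H_j+(1-W_j)H_0.$$
We have $W_j(\tau)\le(\tau/R_j)^\varepsilon$ and $1-W_j(\tau)\le(R_j/\tau)^\varepsilon$. Since $0<p\pm\varepsilon<2$, integration yields
$$\|x\|_{(j-1)}^p-C|x|^{p+\varepsilon}R_j^{-\varepsilon}\le\psi(x)\le\|x\|_{(j)}^p+C|x|^{p-\varepsilon}R_j^\varepsilon,$$
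with $C$ depending only on $p$. Subadditivity of $s\mapsto s^{1/p}$ gives (4). ∎

From now on, $K$ is the least integer with
$$C_pK^{-\gamma}\le\delta,\qquad K\ge42\,bL^2,\tag{5}$$
and $T=R_L$. Both $b$ and $K$ are bounded by powers of $L$ depending only on $p$. Hence
$$\log(nT)\le C(p)\,L\log L.\tag{6}$$

The next theorem allows additive errors, which we shall need for finite groups.

**Theorem 3.** *Let $\rho$ be an $L_1$-distance on $\mathbb R^n$. Suppose that $\rho(x)\le A(d(x)+1)$ for all $x$, and that $\rho(x)\ge d(x)-1$ for $|x|\le T$. Then*
$$9A+3\ge\sqrt L/e.$$

*Proof.* Let $g_1,\dots,g_L,g'$ be independent centered Gaussian vectors in $\mathbb R^k$ with covariance $I/k$. Let $a$ be uniform on $\{1,\dots,b\}$ and independent of them. Put
$$X=g_1\otimes\dots\otimes g_L.$$
Define $U_j$ by replacing the $j$th factor of $X$ with $\sqrt b\,P_ag_j$. Define $Y_j$ by replacing it with $\sqrt b\,P_ag_j+\delta g'$. Then
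$$\mathbb E|X|^2=\mathbb E|U_j|^2=1,\qquad\mathbb E|Y_j|^2\le2,\qquad\mathbb E|Y_j-U_j|\le\delta.$$

We first show that
$$\mathbb E\|U_j\|_{(j-1)}\ge1/e,\qquad\mathbb E\|U_j\|_{(j)}\le\delta.\tag{7}$$
For fixed $\omega$ and $a$, the variable $Z=S_{j-1}(U_j,\omega)$ is a product of $L$ independent variables of the form $\chi^2_l/l$ with $l\ge L$. So $\mathbb EZ=1$ and $\mathbb EZ^2\le(1+2/L)^L\le e^2$. Hölder's inequality
$$\mathbb EZ\le(\mathbb E\sqrt Z)^{2/3}(\mathbb EZ^2)^{1/3}$$
gives $\mathbb E\sqrt Z\ge1/e$. Since $\|x\|_{(j-1)}\ge\mathbb E_\omega\sqrt{S_{j-1}(x,\omega)}$, the first part of (7) follows.

For the second part, note that $S_j(U_j,\omega)$ equals $bS_{j-1}(U_j,\omega)$ if $\omega_j=a$, and is zero otherwise. Therefore
$$\|U_j\|_{(j)}=b^{1/2-1/p}\|U_j\|_{(j-1)}\le\delta|U_j|.$$

Put $s_j=R_j/K$ and $t_j=KR_j$. The function $d$ is $1$-Lipschitz for the Euclidean norm, and $\mathbb E|U_j|^{1\pm\gamma}\le1$. So (4), (5) and (7) imply
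$$\frac{\mathbb Ed(s_jY_j)}{s_j}\ge\frac1e-2\delta,\qquad\frac{\mathbb Ed(t_jY_j)}{t_j}\le3\delta.$$
The inequality $\rho(x)\ge d(x)-1-|x|^2/T$ holds for all $x$, because its right side is negative when $|x|>T$. Also $1/s_j+2s_j/T\le3/K\le\delta$ and $1/t_j\le\delta$. Consequently,
$$\rho_{Y_j}(s_j)\ge\frac1e-3\delta,\qquad\rho_{Y_j}(t_j)\le4A\delta.\tag{8}$$

Now fix the vectors $g_i$, $i\ne j$, and let $\lambda=\prod_{i\ne j}|g_i|$. The function
$$v\mapsto\rho(g_1\otimes\dots\otimes g_{j-1}\otimes v\otimes g_{j+1}\otimes\dots\otimes g_L)$$
is an $L_1$-distance on $\mathbb R^k$, bounded by $A(1+\lambda)(1+|v|)$. Apply Theorem 2 and Lemma 2 to it, with $s=s_j$ and $t=t_j$, and then average over the fixed vectors. Since $\mathbb E\lambda\le1$, condition (5) bounds the averaged error term by $42Ak/(\delta K)\le A\delta$. Together with (8), this gives
$$\frac1e-3\delta-4A\delta\le\frac2\delta\Big(\rho_X(K^{6j-3})-\rho_X(K^{6j+3})\Big)+A\delta.$$

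The random vector $X$ is the same for every $j$. Hence the differences on the right telescope, and their sum over $1\le j\le L$ is at most $\rho_X(K^3)\le2A$. Averaging over $j$, we obtain
$$\frac1e\le3\delta+5A\delta+\frac{4A}{\delta L}=\frac{9A+3}{\sqrt L}.\qquad∎$$

## 4. Application to cyclic groups

Keep the notation of Section 3, and assume that $L$ is large. Let $m\ge(nT)^4$ be an integer, and put
$$Q=\{z\in\mathbb Z^n:\max_i|z_i|<m/2\}.$$

**Lemma 4.** *Let $\pi:\mathbb Z^n\to\Gamma$ be a homomorphism onto a finite group, injective on $Q$. Then $\Gamma$ has an invariant metric $\sigma$ such that $\sigma^p$ is negative definite and*
$$54\,c_1(\Gamma,\sigma)+3\ge\sqrt L/e.$$

*Proof.* For $z\in\mathbb Z^n$, put
$$d'(z)=d(z/\sqrt n),\qquad\varphi(z)=e^{-(d'(z)/T)^p},\qquad d''(z)=T(1-\varphi(z))^{1/p}.$$
The function $\varphi$ is positive definite. The function $h(s)=(1-e^{-s^p})^{1/p}$ is increasing and $h(s)/s$ is decreasing, so $h$ is subadditive. Thus $d''$ is a metric, and
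$$\tfrac12\min(d',T)\le d''\le d'.\tag{9}$$

By Lemma 3, $d'(z)\ge|z|/n$, and hence $\varphi(z)\le e^{1-|z|/(nT)}$. Outside $Q$ we have $|z|\ge m/4+\frac1{2n}\sum_i|z_i|$. Summing geometric series, we get, for large $L$,
$$\sum_{z\notin Q}\varphi(z)\le e^{1-m/(4nT)}(5n^2T)^n\le\frac1{3T^p}.\tag{10}$$

For $\alpha\in\Gamma$, define
$$\tilde\varphi(\alpha)=\sum_{\pi z=\alpha}\varphi(z),\qquad\bar d(\alpha)=\min_{\pi z=\alpha}d''(z),$$
$$\sigma(\alpha)^p=T^p\big(\tilde\varphi(0)-\tilde\varphi(\alpha)\big)+\mathbf 1_{\{\alpha\ne0\}}.$$
The Fourier coefficients of $\tilde\varphi$ are values of the Fourier transform of $\varphi$, so they are nonnegative. The indicator of $\{0\}$ is also positive definite. Hence $\sigma^p$ is negative definite.

Each fibre of $\pi$ contains at most one point of $Q$. By (10), the sum of $\varphi$ over a fibre exceeds its maximum there by at most $1/(3T^p)$. Therefore
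$$\bar d(\alpha)^p+\tfrac23\le\sigma(\alpha)^p\le\bar d(\alpha)^p+\tfrac43,\qquad\alpha\ne0.\tag{11}$$
The quotient distance $\bar d$ is subadditive. For $\alpha,\beta\ne0$, Minkowski's inequality in $\ell_p^2$ and (11) give
$$\sigma(\alpha)+\sigma(\beta)\ge\Big((\bar d(\alpha)+\bar d(\beta))^p+2^p\cdot\tfrac23\Big)^{1/p}\ge\sigma(\alpha+\beta).$$
So $\sigma$ is a metric.

Suppose that $f:\Gamma\to L_1$ satisfies
$$\sigma(\alpha-\beta)\le\|f(\alpha)-f(\beta)\|\le D\sigma(\alpha-\beta).$$
Put $F(u)=f(\pi\lfloor u\rfloor)$ for $u\in\mathbb R^n$, with integer parts taken coordinatewise. This map has period $|\Gamma|$ in every variable. With $u$ uniform on the corresponding torus, let
$$\rho(x)=2\,\mathbb E_u\|F(u+\sqrt n\,x)-F(u)\|.$$
This is an $L_1$-distance, realized by the continuous map $x\mapsto2F(\cdot+\sqrt n\,x)$ into $L_1(L_1)$.

The vector $z=\lfloor u+\sqrt n\,x\rfloor-\lfloor u\rfloor$ satisfies $|z/\sqrt n-x|\le1$, so $|d'(z)-d(x)|\le1$. By (9) and (11), $\sigma(\pi z)\le d(x)+3$. Hence $\rho(x)\le6D(d(x)+1)$.

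If $|x|\le T$, then $z\in Q$. Every other point of its fibre lies outside $Q$, where $d'\ge m/(2n)\ge T$. Thus
$$\sigma(\pi z)\ge\bar d(\pi z)\ge\tfrac12\min(d'(z),T)\ge\tfrac12(d(x)-1),$$
and so $\rho(x)\ge d(x)-1$. Theorem 3, with $A=6D$, finishes the proof. ∎

*Proof of Theorem 1.* If $\psi$ is negative definite, then so is $\psi^s$ for $0<s\le1$ [3]. We may therefore assume that $1<p<2$.

(iii) Given a large $m$, estimate (6) allows us to choose $L\ge c(p)\log m/\log\log m$ with $(nT)^4\le m$. Apply Lemma 4 to the quotient map $\mathbb Z^n\to\mathbb Z_m^n$.

(ii) Given a large $N$, estimate (6) allows us to choose $L\ge c(p)\log\log N/\log\log\log N$ such that $m=(nT)^4$ satisfies $m^n\le N$. Put
$$\pi(z)=\sum_{i=1}^nz_im^{i-1}\pmod N.$$
If $z\ne0$ and all $|z_i|<m$, then the sum is a nonzero integer of absolute value less than $m^n$. So $\pi$ is injective on $Q$, and Lemma 4 applies.

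(i) By (ii), there are distinct primes $N_\nu$ and invariant metrics $\sigma_\nu$ on $\mathbb Z_{N_\nu}$ such that $\sigma_\nu^p$ is negative definite and $c_1(\mathbb Z_{N_\nu},\sigma_\nu)\to\infty$. Rescale them so that
$$\sum_{l>\nu}\max\sigma_l^p\le\min_{\alpha\ne0}\sigma_\nu(\alpha)^p\qquad\text{for every }\nu.$$
For $x\in\mathbb Z$, put
$$d_\infty(x)=\Big(\sum_\nu\sigma_\nu(x\bmod N_\nu)^p\Big)^{1/p}.$$
This is an invariant metric, and $d_\infty^p$ is negative definite.

Represent each residue modulo $N_\nu$ by an integer divisible by $N_1\cdots N_{\nu-1}$. On differences of these representatives, $\sigma_\nu^p\le d_\infty^p\le2\sigma_\nu^p$. Hence
$$c_1(\mathbb Z,d_\infty)\ge\tfrac12\,c_1(\mathbb Z_{N_\nu},\sigma_\nu)$$
for every $\nu$. ∎

## 5. Embedding of a single scale

The counterexample uses many scales at once. For one scale, commutativity gives a strong upper bound. As in the estimate of [2], we use characters and apply the triangle inequality to multiples of an element. The additional step is a truncation along a short generating set.

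**Theorem 4.** *Let $d$ be an invariant metric of negative type on an abelian group $\Gamma$ of order $N\ge16$. For every $t>0$ there is a map $f:\Gamma\to L_1$ such that*
$$\|f(x)-f(y)\|\le C(\log\log N)\,d(x-y)$$
*for all $x,y$, and $\|f(x)-f(y)\|\ge t$ whenever $d(x-y)\ge t$. The constant $C$ is absolute.*

*Proof.* Let $\Sigma_0=\{0\}$. Inductively, choose $x_i$ to minimize $d$ outside $\Sigma_{i-1}$, and put $\Sigma_i=\Sigma_{i-1}+\{0,\pm x_i\}$. Stop when $\Sigma_k=\Gamma$. The $2^k$ subset sums of $x_1,\dots,x_k$ are distinct, so $k\le\log_2N$. Moreover, every $x$ is a signed sum of at most $k$ of the elements $x_i$, each with $d(x_i)\le d(x)$.

By Bochner's theorem, there is a random character $\chi$ with $\mathbb E\chi(x)=e^{-d(x)/t}$. The function $Z(x)=|1-\chi(x)|$ is even and subadditive. Let $0<s\le2$ and $M=\lceil4/s\rceil$. If $Z(x)>s$, then $\big|\frac1M\sum_{l=0}^{M-1}\chi(lx)\big|\le\frac12$. Since $d(lx)\le l\,d(x)$, it follows that
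$$\mathbb P(Z(x)>s)\le\frac2M\sum_{l=0}^{M-1}\big(1-e^{-d(lx)/t}\big)\le\frac{6d(x)}{st}.\tag{12}$$
The resulting bound is trivially true for $s>2$ as well.

Let $\mathcal E$ be the event that $Z(x_i)\le60k\,d(x_i)/t$ for all $i$. By (12), $\mathbb P(\mathcal E)\ge9/10$. On $\mathcal E$, subadditivity gives $Z(x)\le60k^2d(x)/t$ for every $x$. Integrating (12), we obtain
$$\mathbb E\big[Z(x)\mathbf 1_{\mathcal E}\big]\le\frac{d(x)}t\big(1+6\log(60k^2)\big).$$
On the other hand, $1-\operatorname{Re}\chi\le Z\le2$. So if $d(x)\ge t$, then
$$\mathbb E\big[Z(x)\mathbf 1_{\mathcal E}\big]\ge1-\frac1e-\frac15>\frac13.$$
The map $f(x)=3t\chi(x)\mathbf 1_{\mathcal E}$ has the required properties. It takes values in complex $L_1$, which embeds isometrically in real $L_1$. ∎

**Remark.** By the usual duality between distortion and cuts, Theorem 1(ii) shows that the Goemans–Linial relaxation has unbounded integrality gap even when both capacities and demands are circulant.

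For uniform demands on an abelian Cayley graph, Theorem 4 bounds the gap by $O(\log\log N)$, compared with $O(\sqrt{\log N})$ for general graphs [1]. To see this, average an optimal solution $d$ over translations, pass to the quotient by $\{d=0\}$, and let $t$ be half the mean of $d$. The triangle inequality gives $d\le4t$, so at least a third of all pairs are at distance at least $t$.

We do not know whether the gap for uniform demands is bounded, or whether $c_1(\Gamma,d)$ is always bounded by a power of $\log\log N$.
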